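\documentclass[12pt,reqno]{article}

\title{An isoperimetric inequality for bond percolation on planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\begin{document}

\maketitle

\begin{abstract}
  We prove that the square lattice has the largest bond percolation
  threshold among all plane maps with degrees and face lengths at least
  $4$. We also show that $p_c\le 2\sin(\pi/18)$, the value for the
  triangular lattice, for every plane map with minimal degree at least $6$
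  and no vertex of degree $7$. Apart from this exclusion, this answers the
  bond percolation question of Angel, Benjamini and Horesh. No symmetry or
  upper bound on the degrees is assumed.
\end{abstract}

\section{Introduction}

In 1980 and 1981, Kesten \cite{K} and Wierman \cite{W} confirmed two
predictions of Sykes and Essam \cite{SE}:

\begin{thm}[Kesten, Wierman]\label{thm:KW}
  The thresholds for bond percolation on the square and triangular lattices
  are
  \[
    p_c(\Z^2)=1/2, \qquad p_c(\T_6)=2\sin(\pi/18).
  \]
\end{thm}

These lattices are flat, and raising degrees introduces negative curvature.
Angel, Benjamini and Horesh \cite{ABH} proved that $\T_6$ is
isoperimetrically extremal among triangulations with degrees at least $6$,
and asked whether it also has the largest $p_c$. We prove this when no degree
equals $7$, and we prove the corresponding statement for $\Z^2$ in full. A
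\emph{map} will be an infinite connected simple graph, drawn in the plane so
that every bounded set meets finitely many edges.

\begin{thm}\label{thm:main}
  Let $G$ be a map.
  \begin{enumerate}[label=\textup{(\alph*)}]
  \item If all degrees are at least $4$ and all bounded faces have length
    at least $4$, then $p_c(G)\le 1/2$.
  \item If all degrees are at least $6$ and none equals $7$, then
    $p_c(G)\le 2\sin(\pi/18)$.
  \end{enumerate}
  Moreover, writing $p_0$ for the respective bound, every vertex $o$
  satisfies
  \[
    \P_p(o\leftrightarrow\infty)\ge 1-\Big(\frac{1-p}{1-p_0}\Big)^{\sqrt3}
    \qquad\text{for all } p\ge p_0 .
  \]
\end{thm}

Both bounds are sharp by Theorem~\ref{thm:KW}. Case (a) includes all CAT(0)
quadrangulations of the plane, and case (b) includes all $3$-colourable
CAT(0) triangulations. We do not settle the question of \cite{ABH} for
general triangulations containing vertices of degree $7$.

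Theorem~\ref{thm:main} follows from an isoperimetric inequality in which each
boundary edge is weighted by the probability of reaching it. Following
Duminil-Copin and Tassion \cite{DT}, for a finite set of vertices $S\ni o$ let
\[
  \Phi_p(S)=\sum_{xy\in E(G):\ x\in S,\ y\notin S}
  \P_p(o\leftrightarrow x \text{ inside } S).
\]

\begin{thm}\label{thm:iso}
  In either case of Theorem~\ref{thm:main}, $\Phi_{p_0}(S)\ge\sqrt3$ for
  every vertex $o$ and every finite set $S\ni o$.
\end{thm}

Bounding $p_c$ in terms of geometry is a programme that goes back to
Benjamini and Schramm \cite{BS}. Hartarsky, Severo and Teixeira \cite{HST}
recently showed that weak isoperimetric assumptions give $p_c<1$ in general
graphs. For triangulations with degrees at least $6$, the best earlier bound
that we know of is $p_c\le1/2$, due to Georgakopoulos and Panagiotis
\cite{GP}. See \cite{HP,P} for site percolation. Grimmett and Manolescu
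\cite{GM} extended Theorem~\ref{thm:KW} to a large class of isoradial graphs,
which need not be periodic but are flat.

Our tool is the parafermionic observable of Smirnov \cite{S} and Riva and
Cardy \cite{RC}. The idea of summing its local relation to get an identity
along the boundary is taken from \cite{DS,D}, and it was combined with the
method of \cite{DT} on $\Z^2$ in \cite{MS}. The local relation fails once
loops can surround curvature. The new ingredient here is a flat subgraph of
$G$, a sector that branches wherever it meets curvature, whose whole boundary
contributes to the identity with the right sign. No crossing estimates are
used. We show below that the same argument gives strict inequalities for
hyperbolic lattices.

\section{Proof}

We treat the two cases together. Let $(d,g)=(4,4)$ in case (a) and
$(d,g)=(6,3)$ in case (b), and put
\[
  \theta=2\pi/d,\qquad \beta=\pi-\theta=2\pi/g .
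\]
In both cases
\begin{equation}\label{eq:p0}
  p_0=\frac{\sin(\theta/3)}{\sin((\pi+\theta)/3)},\qquad
  1-p_0=\frac{\sin((\pi-\theta)/3)}{\sin((\pi+\theta)/3)} .
\end{equation}

Give every corner of $G$ the angle $\theta$. Define the \emph{excess} of a
vertex $x$, and of a bounded face $F$ of length $|F|$, by
\[
  \kappa(x)=\theta\deg x-2\pi,\qquad \kappa(F)=\beta|F|-2\pi .
\]
A vertex of excess $0$ is \emph{flat}. The hypotheses of
Theorem~\ref{thm:main} are used only in the following form:
\begin{equation}\label{eq:gap}
  \text{every excess is either $0$ or at least $\beta$.}
\end{equation}

If a cycle has interior angles $A_1,\dots,A_n$, then
\begin{equation}\label{eq:GB}
  \sum_{i=1}^n(\pi-A_i)=2\pi+\sum\kappa ,
\end{equation}
where the last sum is over the faces and vertices strictly inside it. This is
the Gauss--Bonnet formula. It follows from Euler's formula, since a disc with
$E$ edges, $n$ of them on the boundary, has $2E-n$ inner corners, which may
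be counted either by vertices or by faces.

\subsection*{The branching sector}

A \emph{frame} at a vertex $x$ is a list $e_0,e_1,\dots,e_d$ of edges that
are consecutive around $x$ in counterclockwise order. We give $e_j$ the
\emph{direction} $j\theta-\beta/2$ modulo $2\pi$, and picture direction $0$
as vertical. If $x$ is flat then $e_0=e_d$. Otherwise these are two different
edges with the same direction, and the counterclockwise angle from $e_d$ to
$e_0$ equals $\kappa(x)$. We call this angle the \emph{gap} at $x$.

Edges of the frame with direction in $[-\beta/2,\beta/2]$ are \emph{up
edges}, and we always take their directions in this interval. The remaining
$d/2$ edges of the frame are \emph{down edges}. Explicitly:
\[
  \begin{array}{c|cc|cc}
    d & \text{up edges} & \text{directions}
      & \text{down edges} & \text{directions}\\ \hline
    4 & e_4,e_0,e_1 & -\frac\pi4,-\frac\pi4,\frac\pi4
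      & e_2,e_3 & \frac{3\pi}4,\frac{5\pi}4 \rule{0pt}{2.8ex}\\[3pt]
    6 & e_6,e_0,e_1,e_2 & -\frac\pi3,-\frac\pi3,0,\frac\pi3
      & e_3,e_4,e_5 & \frac{2\pi}3,\pi,\frac{4\pi}3
  \end{array}
\]
A frame is determined by any one of its down edges together with the
direction of that edge.

An \emph{ascending path} starts at a vertex equipped with a frame. At each
step it takes an up edge of the current frame, say of direction $\alpha$, and
gives the new vertex the frame in which this edge has direction $\alpha+\pi$.
If the path arrives at $x$ by a step of direction $\alpha$ and leaves by a
step of direction $\alpha'$, then the angles on its left and right at $x$ are
\begin{equation}\label{eq:angles}
  \pi-(\alpha'-\alpha)+\eta \qquad\text{and}\qquad
  \pi+(\alpha'-\alpha)+\eta' ,
\end{equation}
where $\{\eta,\eta'\}=\{0,\kappa(x)\}$, according to which side contains the
gap. A \emph{bigon} is a cycle formed by two ascending paths of positive
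length that start at the same vertex with the same frame, end at the same
vertex, and are otherwise disjoint.

\begin{lemma}\label{lem:bigon}
  Ascending paths are self-avoiding. All faces and vertices strictly inside
  a bigon have excess $0$, and no interior angle of a bigon contains a gap.
  Two ascending paths with the same initial vertex and frame and the same
  final vertex have the same final frame.
\end{lemma}

\begin{proof}
  An ascending path cannot backtrack, since no up edge is a down edge.
  Suppose that a part of it forms a cycle. By \eqref{eq:angles}, the
  vertices other than the base point contribute at most $\beta$ in total to
  the left side of \eqref{eq:GB}, and the base point contributes less than
  $\pi$. This is impossible, as the right side is at least $2\pi$.

  Consider a bigon from $u$ to $x$. Let $P$ be the path that has the
  interior on its left, and let $P'$ be the other path. Let
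  $\alpha_0,\alpha_1$ be the directions of the first and last steps of $P$,
  and define $\alpha'_0,\alpha'_1$ similarly. The interior angle at $u$ is
  $\alpha'_0-\alpha_0+2\pi m+\eta$, with $m\in\{0,1\}$ and
  $\eta\in\{0,\kappa(u)\}$. Substituting this and \eqref{eq:angles} in
  \eqref{eq:GB}, we find that the interior angle at $x$ is
  \[
    A=\alpha_1-\alpha'_1-\Lambda .
  \]
  Here $\Lambda$ is the sum of $2\pi m$, the excesses strictly inside the
  bigon, and the gaps contained in the interior angles at vertices other
  than $x$. By \eqref{eq:gap}, either $\Lambda=0$ or $\Lambda\ge\beta$. Since
  $A>0$ and $\alpha_1-\alpha'_1\le\beta$, we conclude that
  \begin{equation}\label{eq:top}
    \Lambda=0,\qquad A=\alpha_1-\alpha'_1>0 .
  \end{equation}
  The angle $A$ runs counterclockwise from the last edge of $P'$ to the last
  edge of $P$. Hence \eqref{eq:top} says that both paths give $x$ the same
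  frame. This angle lies between two down edges, so it contains no gap
  either.

  The last claim follows by induction on the total length of the two paths.
  If one is trivial then so is the other. If not, they begin with a common
  edge or with a bigon, and we remove it.
\end{proof}

Fix a frame at $o$, and let $D$ be the union of all ascending paths from $o$.
This is the \emph{branching sector}. In $\Z^2$ it is a quadrant, and in
$\T_6$ it is a sector of angle $2\pi/3$. By Lemma~\ref{lem:bigon}, each
vertex of $D$ has a well defined frame. Each edge of $D$ is an up edge at one
end and a down edge at the other, where we call it \emph{incoming}. With this
orientation $D$ has no directed cycle. In particular $o$ has no incoming
edge.

\begin{lemma}\label{lem:flat}
  Every bounded face of $D$ is a face of $G$ of length $g$. If a vertex has
  two incoming edges, then the down edges between them are also incoming,
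  and the faces of $G$ between them are bounded faces of $D$.
\end{lemma}

\begin{proof}
  We first show that every edge of $G$ inside a bigon of $D$ belongs to $D$,
  by induction on the number of enclosed faces. Suppose that some up edge at
  a vertex of the bigon points into the interior. Extend it to an infinite
  ascending path. This path is self-avoiding, so it hits the bigon again.
  Since there are no directed cycles, its part up to the first hit cuts the
  bigon into two smaller bigons, and we are done.

  Suppose now that no up edge points into the interior, and use the notation
  of the previous proof. The first edges of $P$ and $P'$ then bound a common
  face $F$, which is inside the bigon and so has length $g$. If
  $\alpha_0=-\beta/2$, then $P$ has a second edge, because
  $\alpha_1>\alpha_1'\ge-\beta/2$. This must be the leftmost up edge, of
  direction $\beta/2$. It makes the angle $\pi-\beta=\theta$ with the first
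  edge, and so it also lies on $F$. In the same way, if $\alpha'_0=\beta/2$
  then $P'$ has a second edge, which is $e_d$ and lies on $F$. For $d=4$
  both conditions hold, and for $d=6$ exactly one does. Thus all $g$ edges
  of $F$ are in the bigon, which is therefore the boundary of $F$. This
  completes the induction.

  Form a spanning tree of $D$ by choosing for each $x\neq o$ the last edge of
  a shortest ascending path from $o$ to $x$. Every fundamental cycle of this
  tree is a bigon. A bounded face of $D$ is surrounded by a cycle of $D$,
  which is a sum modulo $2$ of fundamental cycles. So the face lies inside a
  bigon, and the first claim follows. For the second, extend the two
  incoming edges backwards to ascending paths from $o$. These paths end with
  a bigon.
\end{proof}

\subsection*{Contours}

A down edge at a vertex of $D$ that is not incoming is called a \emph{stub}
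at that vertex. The \emph{slots} at $x$ are the edges of its frame, together
with its gap if $x$ is not flat. Thus a slot is an edge of $D$, a stub or a
gap. By Lemma~\ref{lem:flat}, all stubs and gaps lie in unbounded faces of
$D$. Between each two cyclically consecutive slots we place a \emph{port}.

Let $K$ be a finite connected subgraph of $D$. We walk on the ports at the
vertices of $K$ as follows. From a port at $x$, look at the next slot
counterclockwise.
\begin{itemize}
\item If it is an edge $xy$ of $K$, \emph{follow} it, moving to the port just
  after this edge at $y$. This step has \emph{turning} $\theta-\pi$.
\item Otherwise \emph{cross} it, moving to the next port at $x$. This step
  has turning $-\theta$ if the slot is a gap, and $\theta$ if it is not.
\end{itemize}
This is the usual procedure for tracing faces. The ports are partitioned into
closed walks, called \emph{contours}, one for each face of $K$.

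\begin{lemma}\label{lem:turn}
  The contour of a bounded face of $K$ has total turning $-2\pi$, and the
  contour of the unbounded face has total turning $2\pi$.
\end{lemma}

\begin{proof}
  Crossing all the slots at a vertex gives turning $2\pi$. Hence the contours
  together have turning $2\pi(|V(K)|-|E(K)|)$, and by Euler's formula it is
  enough to consider a bounded face $F$. We use induction on the number of
  edges of $D$ in $F$. If there are none, then by Lemma~\ref{lem:flat} the
  contour follows $g$ edges and crosses nothing, and $g(\theta-\pi)=-2\pi$.
  Otherwise one of these edges has an endpoint in $K$, and we add it to $K$.
  If it brings a new vertex, the turning of the contour does not change. If
  not, it splits $F$ into two faces and lowers the total turning by $2\pi$.
  In both cases the induction hypothesis gives the claim.
\end{proof}

Let $\omega$ be a finite set of edges of $D$, called open, and let $K$ be the
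open cluster of $o$. The outer contour of $K$ crosses the $d/2$ stubs at $o$
one after the other, with turning $\pi$. Let $\gamma=\gamma(\omega)$ be the
rest of this contour. The \emph{winding} of $\gamma$ at one of its ports is
$-\pi/2$ plus the turning accumulated on the way to that port. By
Lemma~\ref{lem:turn}, the winding starts at $-\pi/2$ and ends at $\pi/2$. We
say that a step \emph{meets} an edge if it follows it or crosses it.

\begin{lemma}\label{lem:flip}
  Fix the states of all edges except $e$, and suppose that $\gamma$ meets
  $e$, with winding $w$ just before the first meeting. For one state of $e$
  there is a single meeting. For the other there are two, and $\gamma$ is
  obtained by inserting a closed contour, without changing the windings at
  the original ports. The steps that meet $e$ change the winding according
  to one of the following two rows:
  \[
    \begin{array}{c|l|l}
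      & e\text{ closed} & e\text{ open}\\ \hline
      \textup{(i)} & w\to w+\theta
        & w\to w+\theta-\pi,\quad w+\pi\to w+\theta \rule{0pt}{2.6ex}\\
      \textup{(ii)} & w\to w+\theta,\quad w-\pi\to w+\theta-\pi
        & w\to w+\theta-\pi
    \end{array}
  \]
\end{lemma}

\begin{proof}
  Up to the first meeting, $\gamma$ does not depend on the state of $e$.
  Consider the contours of all open clusters. Changing the state of $e=xy$
  exchanges the successors of the two ports just before $e$. So for one state
  these ports lie on different contours, and for the other these two contours
  are merged. Take the former state, say with the port at $x$ on $\gamma$,
  and let $\ell$ be the contour of the port at $y$.

  If $e$ is closed, then it lies in the unbounded face of $K$, and so $y$
  belongs to another cluster $K'$. Since $K$ contains $o$, which is on an
  unbounded face of $D$, both $K$ and $e$ lie in the unbounded face of $K'$.
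  Thus $\ell$ has turning $2\pi$. When $e$ is opened, $\gamma$ turns by
  $2\pi-\theta$ between the two meetings, which gives (i).

  If $e$ is open, then $\ell$ is a contour of $K$ other than the outer one,
  and has turning $-2\pi$. When $e$ is closed, $\gamma$ turns by
  $-2\pi-(\theta-\pi)$ between the two meetings, which gives (ii). In each
  row the final winding is the same for both states.
\end{proof}

The \emph{phase} of a crossing step of $\gamma$ is the average of the
windings before and after it.

\begin{lemma}\label{lem:phase}
  A gap at any vertex $x$, or a stub at $x\ne o$, is crossed by $\gamma$ if
  and only if $x\in K$, and the phase does not depend on $\omega$. For a gap
  the phase is $-\beta/2$. For a stub it is the representative of the
  direction of the stub in $(\alpha-\pi,\alpha+\pi)$, where $\alpha$ is the
  direction of any ascending step into $x$.
\end{lemma}

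\begin{proof}
  The first claim holds because the slot lies in an unbounded face of $D$.
  Let $P$ be an ascending path from $o$ to $x$. If $x\in K$, we can pass from
  $\omega$ to $\omega\cup P$ and then to $P$, one edge at a time, keeping
  $x$ connected to $o$. By Lemma~\ref{lem:flip} the phase does not change.
  When $\omega=P$, the walk $\gamma$ climbs the right side of $P$, and
  follows an edge of direction $\alpha$ with the winding going from
  $\alpha-\theta/2$ to $\alpha-\pi+\theta/2$. It then crosses the remaining
  slots at $x$ in order, with the stated phases. For $x=o$ the gap is crossed
  in the second step, with phase $-\pi/2+\theta/2=-\beta/2$.
\end{proof}

\subsection*{The inequality}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
  For later use we work with $p=p_0-\eps$, where $\eps\ge0$. Open each edge
  of $D$ with both ends in $S$ independently with probability $p$, and close
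  all other edges. Let $\tau(x)$ be the probability that $x\in K$, so that
  $\tau$ vanishes outside $S$. By the Harris inequality,
  \begin{equation}\label{eq:harris}
    \tau(y)\ge p\,\tau(x)\qquad\text{for every edge $xy$ of $D$ with }y\in S.
  \end{equation}
  Define
  \[
    B=\sum_{xy\in E(D):\ x\in S,\ y\notin S}\tau(x),\qquad
    N=\sum_{x\in D\text{ not flat}}\tau(x),\qquad
    V=\sum_{x\in D}\tau(x).
  \]
  Clearly $\Phi_p(S)\ge B$. We shall prove that
  \begin{equation}\label{eq:key}
    B\ \ge\ \sqrt3+\tfrac12N-15\eps V ,
  \end{equation}
  which for $\eps=0$ implies the theorem.

  Let $f(t)=\sin(2t/3)$, so that
  \begin{equation}\label{eq:f}
    f(m+a)-f(m-a)=2\cos(2m/3)\sin(2a/3).
  \end{equation}
  A step of $\gamma$ that changes the winding from $w$ to $w'$ is given the
  value $f(w')-f(w)$. In every configuration the values add up to
  $f(\pi/2)-f(-\pi/2)=\sqrt3$. We take expectations, and sort the steps by
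  the slot that they use.

  First let $e=xy$ be an edge of $D$ with both ends in $S$, and condition on
  all other edges. In case (i) of Lemma~\ref{lem:flip}, the expected total
  value of the steps meeting $e$ is
  \[
    f(w+\theta)-f(w)-p\,\big[f(w+\pi)-f(w+\theta-\pi)\big],
  \]
  and in case (ii) it is
  \[
    f(w+\theta-\pi)-f(w)+(1-p)\big[f(w+\theta)-f(w-\pi)\big].
  \]
  By \eqref{eq:f} and \eqref{eq:p0}, both are equal to
  \[
    2\cos(2m/3)\,\sin((\pi+\theta)/3)\,(p_0-p),
  \]
  with $m=w+\theta/2$ and $m=w+(\theta-\pi)/2$ respectively. (The vanishing
  at $p=p_0$ is the local relation of the parafermionic observable.) The
  probability that $\gamma$ meets $e$ is at most $\tau(x)+\tau(y)$, and
  degrees in $D$ are at most $7$. So all these edges together contribute at
  most $14\eps V$.

  All other steps are crossings. By \eqref{eq:f}, a crossing with phase
  $\delta$ has value $\lambda\cos(2\delta/3)$, where
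  $\lambda=2\sin(\theta/3)$, except that the sign is reversed for a gap.
  Hence the edges of $D$ leaving $S$ contribute at most $\lambda B$. By
  Lemma~\ref{lem:phase} the gaps contribute $-\lambda\cos(\beta/3)N$, and the
  stubs at $x\neq o$ contribute $\lambda\sigma(x)\tau(x)$, where $\sigma(x)$
  is the sum of $\cos(2\delta/3)$ over their phases $\delta$. Altogether,
  \begin{equation}\label{eq:sum}
    \sqrt3\le\lambda\Big(B-\cos(\beta/3)N
      +\sum_{x\neq o}\sigma(x)\tau(x)\Big)+14\eps V .
  \end{equation}

  In case (a), every stub has phase $\pm3\pi/4$, and so $\sigma=0$. Since
  $\lambda=1$ and $\cos(\beta/3)>1/2$, this proves \eqref{eq:key}.

  \medskip

  In case (b) there are two types of vertices $x\neq o$. Call $x$
  \emph{central} if its middle down edge $e_4$ is incoming. Any stub at such
  a vertex has phase $\pm2\pi/3$, and adds $\cos(4\pi/9)=p_0/2$ to
  $\sigma(x)$. Otherwise call $x$ \emph{lateral}. By Lemma~\ref{lem:flat}, a
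  lateral vertex has exactly one incoming edge. Its two stubs have phases
  $2\pi/3$ and $\pi$, or $-2\pi/3$ and $-\pi$, so that
  $\sigma(x)=-(1-p_0)/2$. We pay for each stub at a central vertex using a
  ray of lateral vertices.

  Suppose that $e_5$ is a stub at a central vertex $x_0$. Let
  $x_0,x_1,x_2,\dots$ be the ascending path that always takes $e_6$. It
  enters each $x_j$, $j\geq1$, through $e_3$. We claim that this is the only
  incoming edge of $x_j$. If not, then by Lemma~\ref{lem:flat} the face
  between $e_3$ and $e_4$ at $x_j$ has all its edges in $D$. One of them is
  $e_5$ at $x_{j-1}$, which is a stub by induction. This contradiction shows
  that $x_1,x_2,\dots$ are lateral. In the same way, if $e_3$ is a stub at
  $x_0$, then always taking $e_2$ gives a ray of lateral vertices. A lateral
  vertex lies on at most one of all these rays, since the ray is recovered
  by tracing incoming edges backwards.

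  Consider a ray with $x_0\in S$, and let $x_k$ be its last vertex before it
  first leaves $S$. By \eqref{eq:harris}, for $1\le j\le k$,
  \[
    p_0\tau(x_{j-1})-(1-p_0)\tau(x_j)\le p_0\tau(x_j)+\eps\tau(x_{j-1}).
  \]
  Summing over $j$ gives
  \[
    p_0\tau(x_0)-(1-p_0)\sum_{j=1}^k\tau(x_j)
    \le p_0\tau(x_k)+\eps\sum_{j=0}^{k-1}\tau(x_j).
  \]
  Different rays leave $S$ through different edges, and each vertex is on at
  most two rays. Summing over the rays, and discarding the remaining lateral
  vertices, we get
  \[
    \sum_{x\ne o}\sigma(x)\tau(x)\le\frac{p_0}2B+\eps V .
  \]
  Now $\lambda=2\sin(\pi/9)=0.684\ldots$, so that $\lambda(1+p_0/2)<1$ and
  $\lambda\cos(2\pi/9)>1/2$. Thus \eqref{eq:sum} again gives \eqref{eq:key}.
\end{proof}

The passage to percolation is the argument of \cite{DT}. We include it to
make clear that it needs no symmetry.

\begin{lemma}\label{lem:DT}
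  If $\Phi_q(S)\ge c>0$ for all finite $S\ni o$, then for all $p\ge q$,
  \[
    \P_p(o\leftrightarrow\infty)\ge1-\Big(\frac{1-p}{1-q}\Big)^c .
  \]
\end{lemma}

\begin{proof}
  Fix a finite set $U\ni o$, and let $h(p)$ be the probability that $o$ is
  connected to the complement of $U$. Let $\mathcal S$ be the set of vertices
  of $U$ that are not connected to the complement. By Russo's formula,
  $(1-p)h'(p)$ is the expected number of closed pivotal edges. If
  $\mathcal S=S\ni o$, these are the edges $xy$ with $x\in S$, $y\notin S$
  and $x$ connected to $o$ inside $S$. The event $\{\mathcal S=S\}$ does not
  depend on edges with both ends in $S$, and $\Phi_p$ increases with $p$.
  Therefore, for $q\le p<1$,
  \[
    (1-p)h'(p)=\sum_{S\ni o}\Phi_p(S)\,\P_p(\mathcal S=S)\ge c\,(1-h(p)).
  \]
  Integrate from $q$ to $p$, and let $U$ exhaust the graph.
\end{proof}

Theorem~\ref{thm:main} follows by taking $q=p_0$ and $c=\sqrt3$. Since case
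(b) allows faces of any length, some vertices of degree $7$ can be handled by
deleting edges.

\begin{coro}
  Let $G$ be a map with all degrees at least $6$. If the subgraph induced by
  the vertices of degree $7$ has a perfect matching, then
  $p_c(G)\le2\sin(\pi/18)$.
\end{coro}

\begin{proof}
  Delete the matching. Each remaining component is planar with degrees at
  least $6$, hence infinite, and Theorem~\ref{thm:main} applies to it.
\end{proof}

\section{Hyperbolic lattices}

It is shown in \cite{ABH} that a triangulation with degrees at least $6$ is
non-amenable if every vertex is within bounded distance of a vertex of higher
degree. In our setting the same assumption makes the bounds on $p_c$ strict.
This comes from the term $N$ in \eqref{eq:key}, which we have not yet used.

\begin{thm}\label{thm:strict}
  Let $G$ be a quadrangulation as in case \textup{(a)}, or a triangulation as
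  in case \textup{(b)}. If for some integer $R\ge1$ every ball of radius $R$
  contains a vertex that is not flat, then
  \[
    p_c(G)\le p_0-9^{-4R-2}.
  \]
\end{thm}

\begin{proof}
  We first claim that from each $x\in D$ some ascending path of length at
  most $4R$ leads to a vertex that is not flat. Suppose not. At a flat vertex
  there is a unique right step, of direction $-\beta/2$, and a unique left
  step, of direction $\beta/2$. Since all faces have length $g$, as long as
  the vertices involved are flat, these two steps taken in either order lead
  to the same vertex. For $d=6$ the step of direction $0$ leads there too.
  So for $0\le i,j\le2R$ there is a well defined flat vertex $x_{i,j}$,
  reached from $x$ by $i$ right steps and $j$ left steps. For $0<i,j<2R$ its
  neighbours in $G$ are $x_{i\pm1,j}$ and $x_{i,j\pm1}$, together with
  $x_{i+1,j+1}$ and $x_{i-1,j-1}$ if $d=6$. Hence the ball of radius $R$
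  around $x_{R,R}$ contains only flat vertices, a contradiction.

  Take $\eps=9^{-4R-2}$ in \eqref{eq:key}, and note that $p=p_0-\eps>1/3$.
  For each $x\in S\cap D$ follow a path as above, stopping at its end or just
  before it first leaves $S$. Let $y$ be the vertex reached. Then $\tau(y)$
  is a term of $N$ or of $B$, and $\tau(x)\le3^{4R}\tau(y)$ by
  \eqref{eq:harris}. Since a vertex has at most three incoming edges, each
  $y$ arises from at most $2\cdot3^{4R}$ vertices $x$. Thus
  $V\le2\cdot9^{4R}(B+N)$, and so $15\eps V\le\frac12(B+N)$.

  Now \eqref{eq:key} gives $\frac32B\ge\sqrt3$. Hence $\Phi_p(S)\ge1$ for
  every finite $S\ni o$, and Lemma~\ref{lem:DT} shows that $p_c\le p$.
\end{proof}

If $G$ is quasi-transitive and has a vertex that is not flat, then the
hypothesis holds for some $R$. This identifies the equality cases.

\begin{coro}
  Among quasi-transitive plane quadrangulations with degrees at least $4$,
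  only $\Z^2$ has $p_c=1/2$. Among quasi-transitive plane triangulations with
  degrees at least $6$ and different from $7$, only $\T_6$ has
  $p_c=2\sin(\pi/18)$.
\end{coro}

\section{Further questions}

The part of the bond percolation question of \cite{ABH} that remains is the
following.

\begin{problem}
  Does case \textup{(b)} of Theorem~\ref{thm:main} hold when vertices of
  degree $7$ are allowed?
\end{problem}

Such a vertex has excess $\pi/3$. This is too little for a sector of angle
$2\pi/3$ to branch without overlapping itself, and Lemma~\ref{lem:bigon}
fails. A sector of angle $\pi/3$ has room to branch, but the stubs along its
sides have phases $\pm\pi/2$ and $\pm5\pi/6$, and their total contribution to
\eqref{eq:sum} has the wrong sign. We expect that a proof will have to use
connections between different branches.

The bound in Theorem~\ref{thm:strict} is presumably far from the truth. The
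correlation length exponent $4/3$ suggests the following.

\begin{problem}
  Under the assumptions of Theorem~\ref{thm:strict}, is
  $p_0-p_c(G)\ge cR^{-3/4}$ for an absolute constant $c>0$?
\end{problem}

Finally, \cite{ABH} also asks about the connective constant, and about the
extremality of the $k$-regular triangulations for $k\ge7$. Our argument rests
on the exact relation \eqref{eq:p0}, and does not address these questions.

\end{document}
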